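\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}

\title[The rank conjecture for products of four spheres]
{The rank conjecture for products of four spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
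\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\frk}{frk}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\begin{abstract}
We prove that if $(\Z/p)^{r}$ acts freely on a finite-dimensional complex with the mod $p$ cohomology ring of a product of four spheres, then $r\le 4$. There is no restriction on the prime, on the dimensions of the spheres or on the action on cohomology. For $p\ge 5$ we also prove that every action of $(\Z/p)^{r}$ on such a complex has an isotropy group of rank at least $r-4$.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a finite-dimensional CW-complex and $p$ a prime. We write $\frk_{p}(X)$ for the largest $r$ such that some finite-dimensional free $(\Z/p)^{r}$-CW-complex is homotopy equivalent to $X$. The \emph{rank conjecture} states that
\[\frk_{p}(S^{n_{1}}\times\dots\times S^{n_{k}})\le k\]
for all primes $p$ and all $n_{1},\dots,n_{k}\ge 1$. It goes back to the work of Conner \cite{Con}; see \cite{AD} for a survey.

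The case $k=1$ is a classical theorem of P.~A.~Smith, and the case $k=2$ was proved by Heller \cite{He} in 1959. For spheres of equal dimension and odd $p$, the conjecture holds by the work of Carlsson \cite{Cs}, Browder \cite{Br} and Adem--Browder \cite{AB}. Okutan and Yal\c{c}\i n \cite{OY} proved it when the dimensions are large compared with their differences, and Hanke \cite{Ha} proved it for $p>3(n_{1}+\dots+n_{k})$. Recently VandeBogert \cite{Va} settled the prime $2$ by proving Carlsson's conjecture at that prime.

For odd $p$ and more than two spheres, each of these results restricts the dimensions. In this paper we settle the conjecture for $k\le 4$ with no such restriction. We do not treat $k\ge 5$.

The primes $2$ and $3$ are handled by an estimate of the total Betti number.

\begin{theorem}\label{small}
Let $G=(\Z/p)^{r}$ and let $X$ be a non-empty finite-dimensional free $G$-CW-complex such that $\beta=\dim H^{\ast}(X;\F_{p})$ is finite.

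$\bullet$ If $p=2$, then $2^{r}\le \beta$.

$\bullet$ If $p=3$, then $3^{r}\le \beta^{2}-\beta+1$.
\end{theorem}

The first inequality is due to VandeBogert \cite{Va}, and we include it for completeness. Our proof of both inequalities is a topological form of his idea of applying the Tate construction to a tensor power.

For the other primes we work in the following setting.

\begin{assumption}\label{Ass}
$G=(\Z/p)^{r}$ and $X$ is a $G$-CW-complex such that:\\
(1) $X$ is finite-dimensional.\\
(2) There is an isomorphism of graded algebras
\[H^{\ast}(X;\F_{p})\cong H^{\ast}(S^{n_{1}}\times\dots\times S^{n_{k}};\F_{p}),\qquad 1\le n_{1}\le\dots\le n_{k}.\]
(3) $k\le 4$.
\end{assumption}

Our main theorem also applies to actions which are not free.

\begin{theorem}\label{main}
Let $G$ and $X$ satisfy Assumption \ref{Ass} and let $p\ge 5$. Then some isotropy group of the action has rank at least $r-k$.
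\end{theorem}

\begin{corollary}\label{cor}
Let $G$ and $X$ satisfy Assumption \ref{Ass}, for any prime $p$. If the action is free, then $r\le k$. In particular the rank conjecture holds for all products of at most four spheres.
\end{corollary}

To prove Theorem \ref{main} we turn the cochains of $X$ into a complex of vector bundles on $\PP^{r-1}$, which is exact if the action is free. On a subvariety of codimension at most two, the products of the two lowest sphere classes give cycles, and these fill a quarter of the complex. Poincar\'e duality controls another quarter. This determines the bundles of cycles up to extension, and their Euler characteristics show that the subvariety is at most a curve. The last step is modelled on Heller's count of dimensions for two spheres.

\section{Complexes of vector bundles attached to $G$-complexes}\label{alg}
In this section $p\ge 5$, $\K$ is an algebraic closure of $\F_{p}$, and $G=\langle g_{1},\dots,g_{r}\rangle\cong(\Z/p)^{r}$. We denote by $\cD$ the derived category of cochain complexes of $\K G$-modules whose total cohomology is finite-dimensional. Every object is represented by a bounded complex. Tensor products and duals $M^{\vee}$ are taken over $\K$, with the usual action of $G$. The only simple $\K G$-module is $\K$, so each $M\in\cD$ is an iterated extension of $\dim H^{\ast}(M)$ shifts of $\K$.

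Put
\[\theta_{i}=g_{i}-1,\qquad \ell_{i}=\sum_{j=1}^{p-1}\frac{(-1)^{j-1}}{j}\theta_{i}^{j}.\]
Then $\K G=\K[\ell_{1},\dots,\ell_{r}]/(\ell_{1}^{p},\dots,\ell_{r}^{p})$. Let $\Lambda=\K[u]/(u^{p})$. For $0\ne w\in\K^{r}$ we consider the homomorphism
\[\Lambda\to \K G,\qquad u\mapsto w_{1}\ell_{1}+\dots+w_{r}\ell_{r},\]
as in the theory of rank varieties \cite{Ca}. The restriction of an object or a morphism along it is marked by a subscript $w$. Since $\ell_{i}$ is a truncated logarithm, the substitution $g_{i}\mapsto g_{i}^{-1}$ sends $\ell_{i}$ to $-\ell_{i}$. Hence $(M^{\vee})_{w}=(M_{w})^{\vee}$, where $u$ acts on the right-hand side by minus its transpose.

We have
\[H^{\ast}(G;\K)={\textstyle\bigwedge}(\lambda_{1},\dots,\lambda_{r})\otimes\K[z_{1},\dots,z_{r}],\qquad {\rm Ext}^{\ast}_{\Lambda}(\K,\K)={\textstyle\bigwedge}(\epsilon)\otimes\K[\tau].\]
If $L_{i}$ is the group algebra of $\langle g_{i}\rangle$, with the other generators acting trivially, then $\lambda_{i}$ and $z_{i}$ are the classes of the extensions
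\begin{equation}\label{ext}
0\to\K\xrightarrow{x}L_{i}/(x^{2})\to\K\to0,\qquad
0\to\K\xrightarrow{x^{p-1}}L_{i}\xrightarrow{x}L_{i}\to\K\to0.
\end{equation}
The choices $x=\theta_{i}$ and $x=\ell_{i}$ give the same classes. The classes $\epsilon$ and $\tau$ are defined in the same way from $u$, and we have $(\lambda_{i})_{w}=w_{i}\epsilon$ and $(z_{i})_{w}=w_{i}^{p}\tau$. Hence for $\zeta\in H^{m}(G;\K)$ with $m>0$,
\[\zeta_{w}=\bar\zeta(w)\,\tau^{m/2}\quad(m\text{ even}),\qquad
\zeta_{w}=\bar\zeta(w)\,\epsilon\tau^{(m-1)/2}\quad(m\text{ odd}),\]
where $\bar\zeta$ is either zero or a homogeneous polynomial of positive degree.

Restriction to $\Lambda$ does not commute with tensor products in general. The following lemma is enough for our purpose. The comparison of two coproducts in its proof follows Carlson and Iyengar \cite{CI}, who treat the subalgebra generated by the $z_{i}$.

\begin{lemma}\label{tensor}
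Let $N\in\cD$ with $\dim H^{\ast}(N)\le p-1$, and let $\zeta\in H^{m}(G;\K)$. If $\zeta_{w}=0$, then the morphism $(\zeta\otimes N)_{w}:N_{w}\to N_{w}[m]$ is zero.
\end{lemma}

\begin{proof}
Let $\otimes'$ be the tensor product given by the coproduct on $\K G$ for which all $\ell_{i}$ are primitive. Restriction commutes with $\otimes'$ if we make $u$ primitive, so $(\zeta\otimes' N)_{w}=0$. It suffices to prove $\zeta\otimes N=\zeta\otimes' N$ in $\cD$ for all $\zeta$. Both sides are linear and multiplicative in $\zeta$, so we may assume that $\zeta$ is $\lambda_{i}$ or $z_{i}$. We drop the index $i$.

Put $L^{e}=L\otimes L$ and
\[\rho=g\otimes g^{-1}-1,\qquad \rho'=\ell\otimes1-1\otimes\ell.\]
We have $g\otimes1=(1+\rho)(1\otimes g)$ and $L^{e}/(\rho)=L$. Taylor's formula for the polynomial $\ell$ gives $\rho'=v\rho$, where the image of $v$ in $L$ is
\[\bar v=g\,\frac{d\ell}{dg}=1-\theta^{p-1}.\]
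In particular $v^{p}=1$. For $\sigma\in\{\rho,\rho'\}$ we have the exact sequences of bimodules
\[E_{1}(\sigma):\ 0\to L\xrightarrow{\sigma}L^{e}/(\sigma^{2})\to L\to0,\qquad
E_{2}(\sigma):\ 0\to L\xrightarrow{\sigma^{p-1}}L^{e}\xrightarrow{\sigma}L^{e}\to L\to0,\]
and they split as sequences of right $L$-modules.

For either coproduct, with antipode $S$, the map $h\otimes y\mapsto\sum h_{(1)}\otimes S(h_{(2)})y$ identifies the tensor product of $L$ and $N$ with $L^{e}\otimes_{L}N$. It turns multiplication by $x$ on the first factor into multiplication by $\sum x_{(1)}\otimes S(x_{(2)})$. So the functor $-\otimes N$ takes the sequences \eqref{ext} with $x=\theta$ to $E_{j}(\rho)\otimes_{L}N$, and the functor $-\otimes'N$ takes those with $x=\ell$ to $E_{j}(\rho')\otimes_{L}N$.

There are morphisms of sequences
\[(\bar v,1,1):E_{1}(\rho')\to E_{1}(\rho),\qquad (1,v,1,1):E_{2}(\rho')\to E_{2}(\rho).\]
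The second one gives $z\otimes N=z\otimes'N$. The first one shows that $\lambda\otimes N$ and $\lambda\otimes'N$ differ by the automorphism $1-\theta^{p-1}$ of $N$. Multiplication by $\theta$ is a natural endomorphism of the objects of $\cD$ which vanishes on the shifts of $\K$. By induction, $\theta^{j}$ vanishes in $\cD$ on every iterated extension of $j$ such shifts. Thus $\theta^{p-1}=0$ on $N$, and $\lambda\otimes N=\lambda\otimes'N$.
\end{proof}

We now let $w$ vary, as in the constructions of vector bundles in \cite{FP,BP}. Regard $w_{1},\dots,w_{r}$ as homogeneous coordinates on $\PP^{r-1}$. For a $\K G$-module $V$, the operator $u=\sum w_{i}\ell_{i}$ is a map $V\otimes\cO(m)\to V\otimes\cO(m+1)$, and $u^{p}=0$. Define a strictly increasing sequence $(e_{j})_{j\in\Z}$ by
\[e_{2j}=pj,\qquad e_{2j+1}=pj+2.\]
For a bounded complex $(M,\partial)$ of $\K G$-modules we define the complex of sheaves
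\[\cT^{n}(M)=\bigoplus_{d+j=n}M^{d}\otimes\cO(e_{j}),\qquad n\in\Z,\]
with differential $\partial+(-1)^{d}u^{e_{j+1}-e_{j}}$. Its fibre at the point $[w]$ is $T(M_{w})$, where for a bounded complex $N$ of $\Lambda$-modules $T(N)$ denotes the total complex of
\[\cdots\to N\xrightarrow{u^{2}}N\xrightarrow{u^{p-2}}N\xrightarrow{u^{2}}N\to\cdots.\]
The functor $H^{\ast}T$ is cohomological on the bounded derived category of $\Lambda$. It vanishes on bounded complexes of free modules, and $H^{n}T(\K)=\K$ for all $n$.

For $M\in\cD$ we put
\[\cF^{n}(M)=\bigoplus_{d}H^{d}(M)\otimes\cO(e_{n-d}).\]
For every $n$ this is a vector bundle of rank $\dim H^{\ast}(M)$. We call a map $\cF^{n}(M)\to\cF^{n}(M')$ \emph{triangular} if it sends the summand with index $d$ into the sum of the summands with indices $d'\le d$.

\begin{lemma}\label{min}
There is a differential $\delta$ on $\cF(M)$ such that $(\cF(M),\delta)$ is homotopy equivalent to $\cT(M)$ as a complex of $\cO$-modules. A morphism $\phi:M\to M'$ in $\cD$ gives a triangular chain map $\cF(\phi):\cF(M)\to\cF(M')$ with diagonal $H^{\ast}(\phi)$. On the cohomology of the fibre at $[w]$, this chain map induces $H^{\ast}T(\phi_{w})$.
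\end{lemma}

\begin{proof}
Choose a $\K$-linear deformation retraction of $(M,\partial)$ onto $H^{\ast}(M)$. It gives a deformation retraction of $(\cT(M),\partial)$ onto $(\cF(M),0)$. The terms $\pm u^{e_{j+1}-e_{j}}$ preserve the index $d$, the homotopy lowers it, and $M$ is bounded. So the homological perturbation lemma (see \cite{Cr}) applies. It yields $\delta$ and mutually inverse homotopy equivalences $\cF(M)\rightleftarrows\cT(M)$, which differ from the original inclusion and projection by terms lowering $d$.

For a chain map $\phi$, we define $\cF(\phi)$ by composing $\cT(\phi)$ with these equivalences. If $\phi$ is a quasi-isomorphism, then $\cF(\phi)$ is an isomorphism and its inverse is triangular. For a general morphism we choose a presentation by a chain map and the inverse of a quasi-isomorphism, and compose the corresponding maps.
\end{proof}

\begin{definition}
A bounded complex of $\Lambda$-modules is \emph{thin} if, in the derived category, it is a finite direct sum of complexes $N$ of the following two kinds:

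$\bullet$ $\dim H^{\ast}(N)=1$.

$\bullet$ $\dim H^{\ast}(N)=2$, and $H^{\ast}(N)$ lies only in even degrees or only in odd degrees.
\end{definition}

Shifts, finite direct sums and duals of thin complexes are thin.

\begin{lemma}\label{thin}
The class $\tau$ acts bijectively on $H^{\ast}T(\K)$ and the class $\epsilon$ acts by zero. If $M\in\cD$ and $M_{w}$ is thin, then the differential of $\cF(M)$ vanishes at $[w]$.
\end{lemma}

\begin{proof}
The cone of $\tau$ is a shift of the complex $\Lambda\xrightarrow{u}\Lambda$, on which $H^{\ast}T$ vanishes. The class $\epsilon$ acts as the connecting homomorphism of $0\to\K\to\Lambda/(u^{2})\to\K\to0$. Since $p\ge5$, both $u^{2}$ and $u^{p-2}$ vanish on $\Lambda/(u^{2})$, so this homomorphism is zero.

A complex of the second kind is a shift of the cone of a class of odd degree, and such a class is a multiple of $\epsilon$. Therefore, if $M_{w}$ is thin, then
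\[\dim H^{n}T(M_{w})=\dim H^{\ast}(M)=\rank\cF^{n}(M)\]
for all $n$. By Lemma \ref{min}, $\delta$ vanishes at $[w]$.
\end{proof}

\begin{proposition}\label{key}
Let $a,b\ge1$ and let $Q(t)=\sum_{d=0}^{a+b}q_{d}t^{d}$ be a non-zero polynomial. Let $\phi:M\to A$ and $\psi:A\to M'$ be morphisms in $\cD$, and let $Z\subset\PP^{r-1}$ be an integral closed subvariety. Suppose that:

$\bullet$ $H^{\ast}(A)$ has Poincar\'e polynomial $Q(t)(1+t^{a})(1+t^{b})$.

$\bullet$ The images of $H^{\ast}(\phi)$ and $H^{\ast}(\psi)$ have Poincar\'e polynomials $Q(t)$ and $t^{a+b}Q(t)$ respectively.

$\bullet$ For all $[w]\in Z$, the complexes $M_{w}$ and $M'_{w}$ are thin and $H^{\ast}T(A_{w})=0$.

\noindent Then $\dim Z\le1$.
\end{proposition}

\begin{proof}
Suppose not. Passing to a subvariety, we may assume $\dim Z=2$. We restrict all bundles to $Z$. By Lemma \ref{thin}, $\cF(M)$ and $\cF(M')$ have zero differential. The complex $\cF=\cF(A)$ is exact on each fibre. Hence $\cK^{n}=\ker\delta^{n}={\rm im}\,\delta^{n-1}$ is a subbundle of $\cF^{n}$, and we have exact sequences
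\begin{equation}\label{FK}
0\to\cK^{n}\to\cF^{n}\to\cK^{n+1}\to0.
\end{equation}

Choose a graded subspace $V\subset H^{\ast}(M)$ which maps isomorphically onto the image of $H^{\ast}(\phi)$. Choose also a graded projection of $H^{\ast}(M')$ onto the image $V'$ of $H^{\ast}(\psi)$. Put
\[\cS^{n}=\bigoplus_{d}V^{d}\otimes\cO_{Z}(e_{n-d}),\qquad \cQ^{n}=\bigoplus_{d}V'^{\,d}\otimes\cO_{Z}(e_{n-d}).\]
These bundles have rank $q=Q(1)$, while $\cF^{n}$ has rank $4q$. By triangularity, the map $\cS^{n}\to\cF^{n}$ given by $\cF(\phi)$ is injective on each fibre, and the map $\cF^{n}\to\cQ^{n}$ given by $\cF(\psi)$ is surjective. Since $\cF(\phi)$ and $\cF(\psi)$ are chain maps, the first map lands in $\ker\delta^{n}$ and the second vanishes on ${\rm im}\,\delta^{n-1}$. So we obtain maps
\[\cS^{n+1}\hookrightarrow\cK^{n+1}\cong\cF^{n}/\cK^{n}\twoheadrightarrow\cQ^{n}.\]

The components of the composite are maps $\cO_{Z}(e_{n+1-d})\to\cO_{Z}(e_{n-d'})$ with $d\le a+b\le d'$. They are sections of negative powers of $\cO_{Z}(1)$, so they vanish. Hence $\cK^{n+1}/\cS^{n+1}$ maps onto $\cQ^{n}$, and $\rank\cK^{n+1}\ge2q$ for all $n$. By \eqref{FK} equality holds. A surjection of vector bundles of equal rank is an isomorphism, and thus
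\begin{equation}\label{SK}
0\to\cS^{n+1}\to\cK^{n+1}\to\cQ^{n}\to0
\end{equation}
is exact.

Let $P(x)=cx^{2}+c'x+c''$ be the Hilbert polynomial of $Z$, where $c>0$. Put
\[\chi_{n}=\chi(Z,\cS^{n})=\sum_{d}q_{d}P(e_{n-d}).\]
The hypotheses on the Poincar\'e polynomials give
\[\chi(Z,\cQ^{n})=\chi_{n-a-b},\qquad \chi(Z,\cF^{n})=\chi_{n}+\chi_{n-a}+\chi_{n-b}+\chi_{n-a-b}.\]
By \eqref{SK} we have $\chi(Z,\cK^{n})=\chi_{n}+\chi_{n-a-b-1}$. Substituting into \eqref{FK}, we get
\begin{equation}\label{rec}
\chi_{n+1}-\chi_{n-a}-\chi_{n-b}+\chi_{n-a-b-1}=0\qquad\text{for all }n.
\end{equation}
Define $\Phi(j)=P(e_{j})+P(e_{j+1})$ and
\[\Psi(j)=\Phi(j)-\Phi(j-a-1)-\Phi(j-b-1)+\Phi(j-a-b-2).\]
The sum of the equations \eqref{rec} for $n=-1$ and $n=0$ is
\begin{equation}\label{zero}
\sum_{d}q_{d}\Psi(-d)=0.
\end{equation}
On the other hand $e_{j}+e_{j+1}=pj+2$, and so
\[\Phi(j)=\frac c2(pj+2)^{2}+\frac c2(e_{j+1}-e_{j})^{2}+c'(pj+2)+2c''.\]
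The first term contributes $cp^{2}(a+1)(b+1)$ to $\Psi(j)$, and the last two contribute nothing. Since $0<e_{j+1}-e_{j}<p$, the contribution of the second term has absolute value less than $cp^{2}$. Hence $\Psi(j)>0$ for all $j$. The $q_{d}$ are non-negative and not all zero, so this contradicts \eqref{zero}.
\end{proof}

\section{Proof of Theorem \ref{small}}
In this section cohomology has coefficients in $\F_{p}$, and $h$ denotes its total dimension. We use the Smith--Floyd inequality (see \cite[Chapter III]{Bre}): if a group $C$ of order $p$ acts on a finite-dimensional $C$-CW-pair $(Y,D)$, then
\[h(Y^{C},D^{C})\le h(Y,D).\]

Up to equivariant homotopy equivalence we may take $X$ to be a finite-dimensional simplicial set with a free $G$-action. We form products in simplicial sets. Put $Y_{j}=X^{j}/G$, where $G$ acts diagonally, and $\gamma=h(Y_{1})$. By the spectral sequence of the covering $X\to Y_{1}$, each group $H^{i}(Y_{1})$ is finite-dimensional. Hence $0<\gamma<\infty$.

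The first projection $Y_{j}\to Y_{1}$ is a fibre bundle with fibre $X^{j-1}$ and structure group $G$. A local system $\mathcal L$ on $Y_{1}$ whose monodromy factors through $G$ is an iterated extension of trivial systems. Therefore
\begin{equation}\label{loc}
\dim H^{\ast}(Y_{1};\mathcal L)\le\gamma\cdot\rank\mathcal L.
\end{equation}

Let $C=\Z/p$ permute the factors of $Y_{p}$ cyclically. A fixed point is the orbit of a point $(x,gx,\dots,g^{p-1}x)$, and $g\in G$ is uniquely determined because the action is free. Thus $Y_{p}^{C}$ is a disjoint union of $p^{r}$ copies of $Y_{1}$, indexed by $G$.

If $p=2$, then the Smith--Floyd inequality, the Serre spectral sequence and \eqref{loc} give $2^{r}\gamma\le h(Y_{2})\le\beta\gamma$.

Let $p=3$. Let $D_{ij}\subset Y_{3}$ be the subspace where the $i$-th and $j$-th coordinates agree. Each $D_{ij}$ is a copy of $Y_{2}$, and any two of them meet in the diagonal copy of $Y_{1}$. Put
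\[D'=D_{12}\cup D_{13},\qquad D=D'\cup D_{23}.\]
The subspace $D$ is $C$-invariant. For $g\ne1$ the points $x,gx,g^{2}x$ are distinct, so $D^{C}$ is the copy of $Y_{1}$ indexed by $g=1$. Hence
\[(3^{r}-1)\gamma\le h(Y_{3},D)\le h(Y_{3},D')+h(D,D').\]

By excision $h(D,D')=h(Y_{2},Y_{1})$, where $Y_{1}$ is the diagonal section of $Y_{2}\to Y_{1}$. The Serre spectral sequence and \eqref{loc} give $h(Y_{2},Y_{1})\le(\beta-1)\gamma$.

The maps $(x,y,z)\mapsto(x,x,z)$ and $(x,y,z)\mapsto(x,y,x)$ are commuting retractions of $Y_{3}$ onto $D_{12}$ and $D_{13}$ over $Y_{1}$. By the Mayer--Vietoris sequence, $H^{\ast}(Y_{3})\to H^{\ast}(D')$ is surjective, and $H^{\ast}(Y_{3},D')$ is the common kernel of the two induced idempotents. These idempotents act on the Serre spectral sequence of $Y_{3}\to Y_{1}$. Their common kernel on the cohomology of the fibre has dimension $(\beta-1)^{2}$. So $h(Y_{3},D')\le(\beta-1)^{2}\gamma$ by \eqref{loc}.

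Altogether $3^{r}-1\le(\beta-1)^{2}+(\beta-1)$, which proves Theorem \ref{small}. \qed

\section{Proof of Theorem \ref{main}}\label{pf}
We may replace $X$ by $X\times(S^{1})^{4-k}$ and $G$ by $G\times(\Z/p)^{4-k}$, where the new factors rotate the circles. This changes neither the isotropy groups nor $r-k$. So we assume $k=4$. We use the notation of Section \ref{alg}, and cohomology has coefficients in $\K$.

Let $A\in\cD$ be the singular cochain complex of $X$. The cup product is a morphism $A\otimes A\to A$. Put $m=n_{1}+\dots+n_{4}$ and
\[Q(t)=(1+t^{n_{1}})(1+t^{n_{2}}),\qquad a=n_{3},\qquad b=n_{4}.\]
Then $\deg Q\le a+b$, and $H^{\ast}(A)$ has Poincar\'e polynomial $Q(t)(1+t^{a})(1+t^{b})$. We construct the remaining data of Proposition \ref{key}.

\begin{lemma}\label{flag}
There are linearly independent classes $x_{1}\in H^{n_{1}}(A)$ and $x_{2}\in H^{n_{2}}(A)$ such that $\langle x_{1}\rangle$ and $\langle x_{1},x_{2}\rangle$ are $G$-stable, $x_{1}^{2}=0$ and $x_{1}x_{2}\ne0$.
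\end{lemma}

\begin{proof}
In positive degrees up to $n_{2}$, the cohomology is spanned by the classes of the individual spheres. Since $G$ is a $p$-group, we can choose $x_{1}$ and $x_{2}$ so that the two subspaces are stable. If $n_{1}<n_{2}$, or if $n_{1}=n_{2}$ is odd, the conditions on the products hold for every such choice.

Suppose that $n_{1}=n_{2}$ is even. The elements of $H^{n_{1}}(A)$ with square zero are the multiples of the sphere classes. They form at most four lines, which $G$ permutes. Since $p\ge5$, each line is stable, and we take two sphere classes.
\end{proof}

For a $G$-stable subspace $W\subset H^{n}(A)$, let $A(W)$ be the subcomplex of $A$ which consists of all cochains of degree less than $n$ and of the $n$-cocycles with class in $W$. Put
\[U_{1}=A(\langle x_{1}\rangle),\qquad U=A\bigl(\langle x_{1},x_{2}\rangle\cap H^{n_{2}}(A)\bigr).\]
Then $U_{1}\subset U$, $H^{\ast}(U_{1})=\langle1,x_{1}\rangle$ and $H^{\ast}(U)=\langle1,x_{1},x_{2}\rangle$. We define
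\[M=U_{1}\otimes U,\qquad M'=M^{\vee}[-m].\]
Let $\phi:M\to A$ be the cup product. The image of $H^{\ast}(\phi)$ is $\langle1,x_{1},x_{2},x_{1}x_{2}\rangle$, and its Poincar\'e polynomial is $Q(t)$.

The projection onto the top cohomology is a morphism $A\to\K[-m]$ in $\cD$. Let $\psi:A\to M'$ be adjoint to the composite
\[A\otimes M\xrightarrow{1\otimes\phi}A\otimes A\to A\to\K[-m].\]
The algebra $H^{\ast}(A)$ satisfies Poincar\'e duality, and this identifies $H^{\ast}(\psi)$ with the transpose of $H^{\ast}(\phi)$. So the image of $H^{\ast}(\psi)$ has Poincar\'e polynomial $t^{m}Q(t^{-1})=t^{a+b}Q(t)$.

\begin{lemma}\label{locus}
There is a closed subset $Y\subset\PP^{r-1}$, defined by at most two homogeneous equations of positive degree, such that $M_{w}$ and $M'_{w}$ are thin for all $[w]\in Y$.
\end{lemma}

\begin{proof}
We have distinguished triangles
\[\K[-n_{1}-1]\xrightarrow{\zeta}\K\xrightarrow{\iota}U_{1}\xrightarrow{\pi}\K[-n_{1}],\qquad
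\K[-n_{2}-1]\xrightarrow{\omega}U_{1}\to U\to\K[-n_{2}].\]
Put $\eta=\pi\circ\omega$. Then $\zeta\in H^{n_{1}+1}(G;\K)$ and $\eta\in H^{n_{2}-n_{1}+1}(G;\K)$ have positive degrees, and $\zeta\eta=0$.

Let $w$ satisfy $\bar\zeta(w)=\bar\eta(w)=0$. The complex $M$ is the cone of $\zeta\otimes U$, and $\dim H^{\ast}(U)=3\le p-1$. By Lemma \ref{tensor},
\[M_{w}\cong U_{w}\oplus U_{w}[-n_{1}].\]
So $M_{w}$ and $M'_{w}$ are thin as soon as $U_{w}$ is thin. Since $\zeta_{w}=0$, the morphism $\iota_{w}$ is split. Since $\eta_{w}=0$, we have $\omega_{w}=\iota_{w}\circ\xi$ for some $\xi\in{\rm Ext}_{\Lambda}^{n_{2}+1}(\K,\K)$. Hence
\begin{equation}\label{Uw}
U_{w}\cong\K[-n_{1}]\oplus\cone(\xi),
\end{equation}
and the cohomology of $\cone(\xi)$ lies in the degrees $0$ and $n_{2}$.

If $n_{2}$ is even, then $U_{w}$ is thin by \eqref{Uw}. In this case we take $Y=\{\bar\zeta=\bar\eta=0\}$.

Suppose that $n_{2}$ is odd. The degrees of $\zeta$ and $\eta$ add up to $n_{2}+2$, so one of them is even. Then $\zeta\eta=0$ implies $\bar\zeta\bar\eta=0$, and one of the polynomials $\bar\zeta$, $\bar\eta$ is zero. Consider the map
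\[\cF^{0}(\omega):\cO(e_{-n_{2}-1})\to\cF^{0}(U_{1})=\cO(e_{0})\oplus\cO(e_{-n_{1}}).\]
Its first component $f$ is either zero or a homogeneous polynomial of positive degree. We take
\[Y=\{\bar\zeta=\bar\eta=f=0\}.\]
At most two of these equations are non-trivial.

Let $[w]\in Y$. The complex $(U_{1})_{w}\cong\K\oplus\K[-n_{1}]$ is thin, so the differential of $\cF(U_{1})$ vanishes at $[w]$. By Lemma \ref{min}, the fibre of $\cF^{0}(\omega)$ at $[w]$ is therefore $H^{0}T(\iota_{w})\circ H^{0}T(\xi)$. By triangularity, $H^{0}T(\iota_{w})$ is the inclusion of the first summand. So $f(w)=0$ means that $H^{0}T(\xi)=0$. Since $\xi$ is a scalar multiple of a power of $\tau$, Lemma \ref{thin} gives $\xi=0$. By \eqref{Uw}, $U_{w}$ is thin.
\end{proof}

Let $s$ be the largest rank of an isotropy group, and suppose that $r\ge s+5$. For a subgroup $E\subset G=\F_{p}^{r}$ let $V_{E}\subset\K^{r}$ be its $\K$-span. If $w\notin V_{E}$, then the image of $\sum w_{i}\ell_{i}$ in $\K[G/E]$ lies outside the square of the augmentation ideal. It is then part of a set of generators of this truncated polynomial algebra, so $\K[G/E]$ is free over $\Lambda$.

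The object $A$ is isomorphic in $\cD$ to the cellular cochain complex of $X$. This complex is bounded, and its terms are products of modules $\K[G/E]$ with $E$ an isotropy group. A product of free $\Lambda$-modules is free. Hence $H^{\ast}T(A_{w})=0$ whenever $w$ lies in no $V_{E}$ with $E$ an isotropy group.

There are finitely many such subspaces $V_{E}$, each of dimension at most $s$. So there is a linear subspace $\Pi\subset\PP^{r-1}$ of dimension $r-1-s\ge4$ which meets none of the $\PP(V_{E})$. By Lemma \ref{locus}, the intersection $Y\cap\Pi$ has an irreducible component $Z$ of dimension at least $2$. With its reduced structure, $Z$ satisfies the hypotheses of Proposition \ref{key}. This is a contradiction, so $s\ge r-4$ and Theorem \ref{main} is proved. \qed

\begin{proof}[Proof of Corollary \ref{cor}]
For $p\ge5$ we apply Theorem \ref{main}. For $p=2$ and $p=3$ we reduce to $k=4$ as above, so that $\beta=16$. Theorem \ref{small} gives $2^{r}\le16$ and $3^{r}\le241<3^{5}$ respectively. In both cases $r\le4$.
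\end{proof}

\section{Examples and remarks}
The bounds in Theorem \ref{main}, Corollary \ref{cor} and Proposition \ref{key} are attained.

\begin{example}
Let $X=S^{2m_{1}-1}\times\dots\times S^{2m_{4}-1}$ with $m_{1}\le\dots\le m_{4}$. Let $g_{i}$ act on the $i$-th factor by a primitive $p$-th root of unity. This is a free action of $(\Z/p)^{4}$, so
\[\frk_{p}(X)=4\]
for every prime $p$. If $(\Z/p)^{r}$ acts through a surjection onto this group, then all isotropy groups have rank $r-4$.

For the free action and $p\ge5$, take the classes of the first two spheres as $x_{1}$ and $x_{2}$. Up to non-zero scalars we have $\zeta=z_{1}^{m_{1}}$ and $\omega=\iota\circ z_{2}^{m_{2}}$, and so $\eta=0$. The set $Y$ of Lemma \ref{locus} is the line $\{w_{1}=w_{2}=0\}\subset\PP^{3}$. Hence the case $\dim Z=1$ occurs in Proposition \ref{key}.
\end{example}

\begin{example}
Assumption \ref{Ass} concerns only the cohomology ring. Let $K$ be a compact connected Lie group of rank $k\le4$ whose integral cohomology has no $p$-torsion. Then $H^{\ast}(K;\F_{p})$ is an exterior algebra on $k$ generators of odd degree. The $p$-torsion subgroup of a maximal torus acts freely on $K$, so Corollary \ref{cor} gives $\frk_{p}(K)=k$. For instance
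\[\frk_{p}(SU(5))=\frk_{p}(Sp(4))=4\]
for all $p$, and $\frk_{p}(F_{4})=4$ for $p\ge5$.
\end{example}

\begin{remark}
Proposition \ref{key} is not limited to four spheres. For a product of $k$ spheres with $n_{1}+\dots+n_{k-2}\le n_{k-1}+n_{k}$ and $p\ge5$, it reduces the rank conjecture to finding a morphism $M\to A$ with two properties: its image in cohomology has Poincar\'e polynomial $\prod_{i\le k-2}(1+t^{n_{i}})$, and $M$ is thin on a closed subset of codimension at most $k-2$. Section \ref{pf} constructs such a morphism for $k=4$. We have no such construction for general actions when $k\ge5$.
\end{remark}

\end{document}
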